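# Reed–Muller codes of fixed codegree achieve capacity for random errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$, we prove that the Reed–Muller code $\mathrm{RM}(n-r-1,n)$ corrects $(1-o(1))\,n^{r-1}/r!$ random errors. This is the Shannon limit, including the leading constant. The previous bound, due to Abbe, Shpilka and Wigderson, was of order $n^{\lfloor (r-1)/2\rfloor}$. For all $3\le r=o(n)$ we determine the threshold up to a factor $e^{o(r)}$. As consequences, we find the sharp design order of degree-$r$ phase states, prove an optimal lower bound for testing them, and improve two classical bounds on covering radii.

## 1. Introduction

Let $\mathrm{RM}(r,n)$ be the code of length $N=2^n$ formed by the polynomials of degree at most $r$ on $\mathbb F_2^n$. Its dimension is $D_n=\sum_{i\le r}\binom ni$. The dual code $\mathrm{RM}(n-r-1,n)$ has a parity-check matrix with columns
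$$v(x)=\Big(\prod_{i\in I}x_i\Big)_{|I|\le r},\qquad x\in\mathbb F_2^n .$$
The *syndrome* of a set or tuple $X$ of points is $\Sigma(X)=\sum_{x\in X}v(x)$.

A set $S$ is *correctable* if no other set of size at most $|S|$ has the same syndrome. These are the error patterns that nearest-codeword decoding corrects without ties. Subsets of correctable sets are correctable. For $r=o(n)$, counting syndromes shows that at most $(1+o(1))k_*$ random errors can be corrected, where
$$k_*=\frac1n\binom nr .$$

### Previous results

Reed–Muller codes achieve capacity at constant rate for erasures [K+] and for errors [RP, AS]. Abbe, Shpilka and Wigderson [ASW] studied the four extremal regimes: erasures or errors, at rate tending to $0$ or to $1$. They proved capacity results in three of them (see also [SS]) and left errors at high rate open.

In that regime they showed that about $\binom n{\lfloor (r-1)/2\rfloor}$ random errors can be corrected when $r=o(\sqrt{n/\log n})$. This is roughly the square root of capacity. Saptharishi, Shpilka and Volk [SSV] made the bound algorithmic. To my knowledge the exponent has not been improved since, and improving it is posed again in the 2026 paper [AAGW]. For $r=3$, the known bound is about $n$, while $k_*\sim n^2/6$.

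### New results

**Theorem 1.** Fix $\varepsilon\in(0,1/2)$, and let $3\le r=r(n)=o(n)$.

**(a)** If $k\le(1-\varepsilon)^rk_*$, then a uniformly random $k$-subset of $\mathbb F_2^n$ is correctable with probability $1-2^{-\Omega(n)}$.

**(b)** If $k\ge(1+\varepsilon)^rk_*$, then the syndrome of $k$ independent uniform points is within total variation distance $2^{-n+o(n)}$ of uniform on its parity class. This class consists of the vectors whose coordinate $I=\emptyset$ equals $k\bmod 2$.

For fixed $r\ge3$, part (a) says that $\mathrm{RM}(n-r-1,n)$ achieves the capacity of the binary symmetric channel in the sense of [ASW]. The restriction $r\geq 3$ cannot be relaxed to $r\ge2$. For $r=2$, any four points lie in a 3-flat, which is a codeword of weight 8, so no set of four or more points is correctable.

For unbounded $r$, the theorem leaves a factor $e^{o(r)}$ and does not determine the leading constant. It also gives no efficient decoder.

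Write $\mathrm{cr}(r,n)$ for the covering radius of $\mathrm{RM}(r,n)$.

**Corollary 2.** For fixed $r\ge 3$,
$$\mathrm{cr}(r,n)\le 2^{n-1}-(1-o(1))\sqrt{\frac{n^{r-1}}{r!}}\;2^{n/2},
\qquad
\mathrm{cr}(n-r-1,n)\le(2+o(1))\frac{n^{r-1}}{r!}.$$

In the first bound, the best previous coefficient of $2^{n/2}$ was the constant $\frac{\sqrt{15}}2(1+\sqrt2)^{r-2}$ of Carlet and Mesnager [CM]. Sphere covering shows that the coefficient is $O(n^{r/2})$. In the second bound, Cohen and Litsyn [CL] had $r$ in place of $2$, and sphere covering shows that the constant is at least $1$. See [EWS] for these comparisons.

The *degree-$r$ phase states* are $\psi_P=N^{-1/2}\sum_x(-1)^{P(x)}|x\rangle$ with $P\in\mathrm{RM}(r,n)$.

**Corollary 3.** Fix $r\ge3$ and $\varepsilon>0$. The trace distance between $\mathbb E_P(\psi_P\psi_P^*)^{\otimes k}$ and the corresponding Haar moment is $2^{-\Omega(n)}$ for $k\le(1-\varepsilon)k_*$, and is $1-o(1)$ for $k\ge(1+\varepsilon)k_*$. Testing whether a state is a degree-$r$ phase state, or at a fixed distance from all of them, requires $(1-o(1))k_*$ copies.

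The previous testing lower bound was $\Omega(n^{\lfloor(r-1)/2\rfloor})$ [AAGW]. Ours matches the $O(n^{r-1})$ upper bound that follows from [ABDY]. It proves the bound conjectured in [AAGW] in the case of $\mathbb F_2$ and constant distance.

### Method

Our interest in moments of group orbits comes from Kueng, Zhu and Gross [KZG], who derive recovery guarantees for Clifford orbits from symmetry. The moment operator of a group orbit commutes with the group, so it has few eigenspaces and can be analysed explicitly. A comparison of fourth and second moments then supplies the necessary lower bound. Two steps of our proof resemble these, without using their theorems: Lemma 6 analyses a moment operator for $\mathrm{GL}_n(\mathbb F_2)$, the CNOT subgroup of the Clifford group, and Lemma 7 compares fourth and second moments. Boosting a weak estimate by averaging over subspaces is inspired by [RP, AS].

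The proof has four steps.

1. Below capacity, the syndrome has a small advantage in detecting whether a given point is an error (§2).
2. After a slight increase in dimension, this advantage implies that the syndrome almost determines a low-degree function $h$ of a bounded number of coordinates of the errors (§3).
3. Such a function cannot have certain short approximate periods (§4).
4. If decoding fails with non-negligible probability, then $h$ has these periods (§5).

## 2. Reduction to an amplification statement

Besides Hoeffding's inequality, we use three published facts.

**Fact A** [W, KeS]. The evaluation vectors of degree at most $s$ of any $2^a$ distinct points of $\mathbb F_2^n$ span a space of dimension at least $\sum_{i\le s}\binom ai$.

**Fact B** (Steinitz lemma [GS]). Vectors of norm at most $R$ with sum zero in a $d$-dimensional normed space can be ordered so that every partial sum has norm at most $dR$.

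**Fact C** (Bonami's inequality [O, Ch. 9]). A real function $g$ of Fourier degree at most $s$ on a Boolean cube satisfies $\mathbb Eg^4\le9^s(\mathbb Eg^2)^2$.

The syndrome is symmetric in the points and additive under concatenation. Affine substitutions do not increase degree. Hence, for every affine map $A:\mathbb F_2^n\to\mathbb F_2^t$, the syndrome $\Sigma(AX)$ is a function of $\Sigma(X)$. In particular, affine bijections act bijectively on syndromes.

For independent uniform $x_i\in\mathbb F_2^t$, define the *detection advantage*
$$\alpha(t,M)=d_{\rm TV}\big(\Sigma(0,x_2,\dots,x_M),\ \Sigma(x_1,x_2,\dots,x_M)\big).$$

Let $X$ be uniform in $(\mathbb F_2^n)^k$. Given $X$, let $Y$ be uniform among the $k$-tuples with the same syndrome. We call $(X,Y)$ a *replica pair*. Both marginals are uniform. The joint law is invariant under swapping $X$ and $Y$, and under applying one affine bijection to all the points. Put
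$$p(n,k)=\Pr[\,Y\text{ is not a reordering of }X\,].$$

**Lemma 4.**

1. The syndrome of $M$ uniform points of $\mathbb F_2^t$ is within $2D_t\,\alpha(t,M)$ of uniform on its parity class. In particular, $tM\le D_t-2$ implies $\alpha(t,M)\ge1/(4D_t)$.
2. If $2k^2\le N$, a random $k$-set fails to be correctable with probability at most $4p(n,k)$.
3. We have $1-p(n,k)\le k!\,2^{D_n-nk}$.

*Proof.* (1) Let $\mu$ be the law of the syndrome of $M-1$ points. Translating all points by $y$ shows that the shift of $\mu$ by $v(y)$ is at distance $\alpha$ from the $M$-point law, for every $y$. So shifting $\mu$ by $v(0)+v(y)$ moves it by at most $2\alpha$. By convexity, the same holds for the $M$-point law.

The vectors $v(0)+v(y)$ span the even parity class, and each member of that class is a sum of fewer than $D_t$ of them. Averaging over all these shifts gives the first claim. If $tM\le D_t-2$, the $M$-point law is supported on at most half of its parity class, which gives the second claim.

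(2) Suppose $X$ is an ordering of a $k$-set $S$ that is not correctable. Some $T\ne S$ with $|T|=k-2i$, $i\ge0$, has the same syndrome. Adjoin to $T$ two copies each of $i$ further points, and order the result. This gives $\binom{N-|T|}{i}k!/2^i\ge k!$ tuples with syndrome $\Sigma(S)$, none of which is an ordering of $S$. So, given $X$, the tuple $Y$ fails to be a reordering with probability at least $1/2$. Finally, $X$ has distinct entries with probability at least $1/2$.

(3) Each syndrome contributes at most $k!/N^k$ to $1-p(n,k)$. ∎

**Proposition 5 (amplification).** Fix $\eta\in(0,1/2)$. Let $n\to\infty$ along any sequence, with positive integer parameters satisfying
$$r=o(n),\qquad 2^{8r}n=o(k),\qquad k\le(2en/r)^r, \tag{1}$$
as well as $t\le(1-\eta)n$ and $M\ge(1+\eta)k$. If $\alpha(t,M)\ge2^{-n}$, then $p(n,k)\le2^{-\Omega(n)}$.

*Proof of Theorem 1 from Proposition 5.* Condition (1) holds whenever $2^{-r-1}k_*\le k\le2^{r+1}k_*$. Indeed, $(n/r)^r\le\binom nr\le(en/r)^r$, and for $3\le r=o(n)$ we have
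$$\frac{k}{2^{8r}n}\ge\frac1{2n^2}\Big(\frac n{512r}\Big)^r\ge\frac1{2n^2}\Big(\frac n{1536}\Big)^3\longrightarrow\infty .$$
This is the only use of $r\ge3$. Note also that $k$ and $D_n$ are $2^{o(n)}$.

(a) By monotonicity we may take $k=\lfloor(1-\varepsilon)^rk_*\rfloor$. Put $\eta=\varepsilon/4$, $t=\lfloor(1-\eta)n\rfloor$ and $M=\lceil(1+\eta)k\rceil$. For large $n$,
$$tM\le(1+2\eta)(1-4\eta)^r\binom nr\le(1-2\eta)^r\binom nr\le\binom tr\le D_t-2 .$$
Lemma 4(1) gives $\alpha(t,M)\ge2^{-n}$. Now apply Proposition 5 and Lemma 4(2).

(b) Adding independent points cannot increase the distance from uniform. By Lemma 4(1), it therefore suffices to show that $\alpha(n,M)<2^{-n}$ for large $n$, where $M=\lceil(1+\varepsilon)^rk_*\rceil$.

Suppose this fails along a subsequence. Put $\eta=\varepsilon/10$, $n'=\lceil n/(1-\eta)\rceil$ and $k=\lfloor M/(1+\eta)\rfloor$. Proposition 5, in dimension $n'$ with $t=n$, gives $p(n',k)\to0$. On the other hand,
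$$D_{n'}\le(1+o(1))(1+2\eta)^r\binom nr,\qquad nk\ge(1+2\eta)^{3r-1}\binom nr ,$$
and $\log_2k\le n'-n$. So Lemma 4(3) gives $1-p(n',k)\le2^{D_{n'}-nk}\to0$, a contradiction. ∎

In §§3–5 we assume the hypotheses of Proposition 5 and take $n$ large. Implied constants may depend on $\eta$. Set
$$K=\lfloor(1+\eta/2)k\rfloor,\qquad q=2^{4r}.$$
Then
$$K=2^{o(n)},\qquad q^2n=o(K),\qquad K-k=\Omega(K). \tag{2}$$

## 3. The syndrome determines a local observable

Norms of functions are $L^2$ norms for the uniform measure. The characters of $(\mathbb F_2^n)^K$ are $\chi_B(X)=(-1)^{\sum_ib_i\cdot x_i}$, indexed by $B=(b_1,\dots,b_K)$. Let $|B|$ be the number of nonzero $b_i$, and let $\langle B\rangle$ be their span. A function has *degree at most $w$* if its Fourier expansion involves only characters with $|B|\le w$.

On functions of $K$ points of $\mathbb F_2^n$, define
$$Qg=g-\mathbb E[g\mid\Sigma].$$
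This is an orthogonal projection, and it commutes with $\mathrm{GL}_n(\mathbb F_2)$.

**Lemma 6.** There are $j=O(1)$, $w=O(n)$ and a symmetric function $h:(\mathbb F_2^j)^K\to\mathbb R$ of degree at most $w$ such that
$$\mathbb Eh=0,\qquad \tfrac12\le\|h\|^2\le1,\qquad \|Qh\|^2\le2^{-\Omega(n)} .$$
In the last bound, $h$ is evaluated on the first $j$ coordinates of each point.

*Proof.* **Step 1: a smoothed test.** Consider the two laws that define $\alpha=\alpha(t,M)$. Let $F:(\mathbb F_2^t)^M\to\{0,1\}$ indicate that the syndrome is more likely under the first law than under the second. Put
$$f(x_1,\dots,x_K)=\mathbb E[F\mid x_1,\dots,x_K]-\mathbb EF .$$
Then $f$ is a $\mathrm{GL}_t$-invariant function of $\Sigma(x_1,\dots,x_K)$. It satisfies $\mathbb Ef=0$, $\|f\|\le1$ and $\mathbb E[f\mid x_1=0]=\alpha$.

Since $F$ is symmetric, passing from $F$ to $f$ multiplies the Fourier mass on $|B|=i\ge1$ by $\binom Ki/\binom Mi\le\theta^i$, where $\theta=(1+\eta/2)/(1+\eta)<1$. Thus
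$$\sum_{|B|>w}\hat f(B)^2\le\theta^w\quad\text{for every }w. \tag{3}$$

Let $a_i=\sum_{\dim\langle B\rangle=i}\hat f(B)^2$, so that $a_0=0$ and $a_i\le1$. Since $\sum_{b\ne0}\hat f(b,0,\dots,0)=\alpha$, Cauchy–Schwarz gives
$$a_1\ge\alpha^22^{-t}\ge2^{-3n}. \tag{4}$$

**Step 2: averaging over subspaces.** Write ${m\brack i}$ for the number of $i$-dimensional subspaces of $\mathbb F_2^m$. For a subspace $R\le\mathbb F_2^n$ of dimension $i\le t$, choose a linear injection $\iota:R\to\mathbb F_2^t$ and define
$$\phi_R=\sum_{\langle B\rangle=R}\hat f(\iota B)\,\chi_B .$$
By the invariance of $f$, this does not depend on $\iota$. The functions $\phi_R$ are symmetric and mutually orthogonal, and $\mathrm{GL}_n$ permutes them. Also $\|\phi_R\|^2=a_i/{t\brack i}$.

If $W$ is the image of a linear injection $A:\mathbb F_2^t\to\mathbb F_2^n$, then
$$\sum_{R\le W}\phi_R(X)=f(A^{\mathsf T}X).$$
This is a function of $\Sigma(X)$. Average it over all $t$-dimensional subspaces $W$ of a fixed space $V$ of dimension $m\ge t$. The result is a function $f_V$ with $Qf_V=0$, and
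$$f_V=\sum_{i=1}^tf_{V,i},\qquad f_{V,i}=\frac{{t\brack i}}{{m\brack i}}\sum_{R\le V,\ \dim R=i}\phi_R .$$
Put $a_i(m)=\|f_{V,i}\|^2=a_i{t\brack i}/{m\brack i}$.

**Step 3: making one term dominate.** Increasing $m$ by one multiplies $a_i(m)$ by $(2^{m+1-i}-1)/(2^{m+1}-1)$. Hence, ignoring indices with $a_i=0$:

(∗) For $i>i'$, each increase of $m$ by one multiplies $a_i(m)/a_{i'}(m)$ by at most $2^{-(i-i')}$.

Let $u=\lfloor\eta n/3\rfloor$, $J=\lceil10/\eta\rceil$ and $\ell=\lfloor u/(2J)\rfloor$. For $m\ge t+u$, (4) and (∗) give $a_i(m)/a_1(m)\le2^{3n-(i-1)u}$. So any index maximizing $a_i(m)$ lies in $\{1,\dots,J\}$.

Among the $J+1$ dimensions $t+u+2s\ell$ with $0\le s\le J$, two share a maximizing index $j$. Let $m$ be the smaller of the two, plus $\ell$. Apply (∗) from the smaller dimension when $i>j$, and from the larger one when $i<j$. This gives
$$a_i(m)\le2^{-\ell|i-j|}a_j(m)\quad\text{for all }i .$$
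We also have $m\le n-u$, and (∗) implies $a_j\ge a_1\ge2^{-3n}$.

For $\dim R=j$ and $\dim V=m$, put
$$e_R=\frac{\phi_R}{\|\phi_R\|},\qquad s_V=\frac{f_{V,j}}{\|f_{V,j}\|}={m\brack j}^{-1/2}\sum_{R\le V}e_R .$$
Since $Qf_V=0$,
$$\|Qs_V\|^2\le\sum_{i\ne j}\frac{a_i(m)}{a_j(m)}\le4\cdot2^{-\ell}. \tag{5}$$

**Step 4: the moment operator of the orbit.** The unit vectors $s_V$ form a $\mathrm{GL}_n$-orbit in $E=\operatorname{span}\{e_R\}$. We show that its moment operator $\mathcal M=\mathbb E_V\,s_Vs_V^{\mathsf T}$ is scalar on almost all of $E$. This is a standard Grassmann-scheme computation [D], which we include.

Let $\beta_i={m\brack i}/{n\brack i}$ be the probability that a random $V$ contains a given $i$-dimensional subspace. Then $\beta_{i+1}\le2^{-u}\beta_i$, and
$$\mathcal M_{R,R'}={m\brack j}^{-1}\beta_{2j-\dim(R\cap R')} .$$

Let $E_0$ consist of the vectors $\sum z_Re_R$ such that $\sum_{R\supseteq R_0}z_R=0$ for every $R_0$ of dimension $j-1$. Its codimension in $E$ is at most ${n\brack j-1}$. Summing these equations shows that they also hold for every $R_0$ of smaller dimension. Möbius inversion in the subspace lattice of a fixed $R$ therefore gives
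$$\sum_{R':\,R'\cap R=R_0}z_{R'}=\mu(R_0,R)\,z_R\qquad(R_0\le R),$$
where $\mu$ is the Möbius function. So $\mathcal M$ acts on $E_0$ as the scalar
$$\lambda={m\brack j}^{-1}\sum_{R_0\le R}\mu(R_0,R)\,\beta_{2j-\dim R_0}={n\brack j}^{-1}\big(1+O(2^{-u})\big).$$
Here the term $R_0=R$ dominates because $j\le J$.

Let $\Pi_0$ be the orthogonal projection onto $E_0$. Since $\mathcal M$ is positive semidefinite, $\mathcal M\succeq\lambda\Pi_0$. By (5),
$$\sum_R\|Qe_R\|^2\le\operatorname{tr}(Q\Pi_0)+{n\brack j-1}\le\frac{4\cdot2^{-\ell}}{\lambda}+{n\brack j-1}.$$
The ${n\brack j}$ terms on the left are equal by symmetry. Hence
$$\|Qe_R\|^2\le8\cdot2^{-\ell}+O(2^{-n})=2^{-\Omega(n)} .$$

**Step 5: truncation.** Let $R$ be spanned by the first $j$ coordinate vectors, and let $h$ be the part of $e_R$ of degree at most $w=\lceil4n/\log_2(1/\theta)\rceil$. By (3), $\|e_R-h\|^2\le\theta^w/a_j\le2^{-n}$. This $h$ has all the stated properties. ∎

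## 4. The observable is not periodic

Put $G=\mathbb F_2^j$ and $d=|G|=O(1)$. Let $\mathbb Z[G]$ be the group ring, with basis elements $[a]$ and product $[a][b]=[a+b]$.

The *type* of a tuple $(g_i)$ in $G$ is $\sum_i[g_i]$. The type of a tuple in $\mathbb F_2^n$ is the type of its projection to the first $j$ coordinates. Since $h$ is symmetric, we may write it as a function $h(\tau)$ of the type.

Let $\pi$ be the multinomial law of the type of $K$ uniform points. For a constant $C$, let
$$\mathcal T_C=\Big\{\tau\in\mathbb Z[G]:\ \sum_a\tau_a=K,\ \ \max_a|\tau_a-K/d|\le C\sqrt{nK}\Big\}.$$
By (2), every $\tau\in\mathcal T_C$ has positive entries.

**Lemma 7.** There are $a,b\in G$ and $C=O(1)$ such that $\gamma=q([a]-[b])$ satisfies
$$\sum_{\tau\in\mathcal T_C}\pi(\tau)\big(h(\tau+\gamma)-h(\tau)\big)^2\ge\frac1{4K}.$$

*Proof.* Consider symmetric functions of degree at most $w$ on $G^m$, for $K-q\le m\le K$. Let $\mathsf T_a$ be the operator that fixes the last argument to $a$, and let $\mathsf A$ average over the last argument. Both reduce $m$ by one. By symmetry, $\mathsf T_a\mathsf T_b=\mathsf T_b\mathsf T_a$, and
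$$\|g\|^2-\|\mathsf Ag\|^2=\mathbb E_a\|(\mathsf T_a-\mathsf A)g\|^2=\sum_B\frac{|B|}m\hat g(B)^2\le\frac{2w}K\|g\|^2 . \tag{6}$$

By (2), it follows that $\|\mathsf T_a-\mathsf A\|\le\sqrt{2dw/K}=o(1/q)$. As $\|\mathsf A\|\le1$, each product $\mathsf T_a^i\mathsf T_b^{q-1-i}$ is within $o(1)$ of $\mathsf A^{q-1}$ in operator norm, uniformly in $i$. Equation (6) also gives $\|\mathsf A^{q-1}g\|\ge(1-o(1))\|g\|$. The factorization
$$\mathsf T_a^q-\mathsf T_b^q=\sum_{i=0}^{q-1}\mathsf T_a^i\mathsf T_b^{q-1-i}(\mathsf T_a-\mathsf T_b)$$
now yields
$$\|(\mathsf T_a^q-\mathsf T_b^q)h\|\ge(1-o(1))\,q\,\|(\mathsf T_a-\mathsf T_b)h\| .$$

Since $\mathbb Eh=0$, (6) gives $\mathbb E_{a,b}\|(\mathsf T_a-\mathsf T_b)h\|^2\ge2\|h\|^2/K\ge1/K$. So for some $a,b$, the function $g=(\mathsf T_a^q-\mathsf T_b^q)h$ on $G^{K-q}$ has $\|g\|^2\ge1/K$.

Let $\tau$ be the type of $K-q$ uniform points together with $q$ copies of $b$. Then $g=h(\tau+\gamma)-h(\tau)$. Hoeffding's inequality gives $\Pr[\tau\notin\mathcal T_C]\le2de^{-C^2n}$. As a function of bits, $g$ has degree at most $jw$. By Cauchy–Schwarz and Fact C,
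$$\mathbb E\big[g^2\,1_{\tau\notin\mathcal T_C}\big]\le3^{jw}\|g\|^2\big(2de^{-C^2n}\big)^{1/2}\le\tfrac12\|g\|^2$$
for a sufficiently large constant $C$, because $jw=O(n)$.

Finally, for $\tau_0\in\mathcal T_C$,
$$\frac{\Pr[\tau=\tau_0]}{\pi(\tau_0)}=\prod_{i=0}^{q-1}\frac{d\,((\tau_0)_b-i)}{K-i}\le\big(1+O(\sqrt{n/K})\big)^q\le2 .$$
The last two displays prove the lemma. ∎

## 5. Decoding failures create periods

**Lemma 8.** Suppose $p=p(n,k)=2^{-o(n)}$. For every constant $C$ and all $a,b\in G$, the shift $\gamma=q([a]-[b])$ satisfies
$$\sum_{\tau\in\mathcal T_C}\pi(\tau)\big(h(\tau+\gamma)-h(\tau)\big)^2\le2^{o(n)}\|Qh\|^2 .$$

*Proof.* Put $L=\sqrt{n\log_2(K/p)}$. Then $L=o(n)$ and $\log(K/p)=o(L)$.

Let $(X,Y)$ be a replica pair of $k$-tuples, with types $\sigma$ and $\sigma'$. Let $\mathcal B$ be the event that all entries of $\sigma$ and $\sigma'$ are within $\sqrt{LK}$ of $k/d$. Define the set of *popular shifts*
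$$\mathcal D=\{\Delta\in\mathbb Z[G]:\ \Pr[\mathcal B,\ \sigma'-\sigma=\Delta]\ge2^{-L}\}.$$
Each $\Delta\in\mathcal D$ has coefficient sum zero and $\|\Delta\|_\infty\le2\sqrt{LK}$. The symmetries of the replica pair show that $\mathcal D=-\mathcal D$ and that $\mathcal D$ is invariant under multiplication by each $[g]$. So the additive group $\Gamma$ generated by $\mathcal D$ is an ideal of $\mathbb Z[G]$. By Hoeffding's inequality,
$$\Pr[\sigma'-\sigma\notin\mathcal D]\le4de^{-2L}+(2k+1)^d2^{-L}\le2^{-L/2}. \tag{7}$$

**Step 1: choosing one collision.** Call a tuple *generic* if its evaluation vectors of degree at most $2r$ are linearly independent. By (1),
$$\binom{\lceil n/2\rceil}{2r}\ge\Big(\frac n{4r}\Big)^{2r}\ge k .$$
By Fact A, the span of fewer than $k$ such vectors contains the evaluation vectors of fewer than $2^{\lceil n/2\rceil}$ points. Exposing the points one at a time shows that $X$ is generic except with probability $k2^{-\lfloor n/2\rfloor}=o(p)$. The same holds for $Y$.

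Put $\nu=\sum_i\delta_{y_i}-\sum_i\delta_{x_i}$. With probability at least $p/2$, both tuples are generic and $\nu\ne0$.

For an affine map $U:\mathbb F_2^n\to G$, write $U_*\nu=\sum_z\nu(z)[Uz]$. If $U$ is fixed and surjective, affine invariance shows that $U_*\nu$ has the law of $\sigma'-\sigma$. A uniform affine $U$ is surjective except with probability at most $d2^{-n}$. By (7) and averaging, we can therefore fix generic $X,Y$ with $\nu\ne0$ and
$$\Pr_U[U_*\nu\notin\mathcal D]\le\frac2p\big(2^{-L/2}+d2^{-n}\big)\le2^{-L/4}. \tag{8}$$

**Step 2: $\gamma\in\Gamma$.** We take derivatives along the affine orbit of $\nu$, in the spirit of [KaS]. Let $\ell_1,\dots,\ell_s$ be affine forms on $\mathbb F_2^n$ with $1\le s<L/4$, and let $A=\{\ell_1=\dots=\ell_s=1\}$. Fix $g\in G$. For $\omega\in\{0,1\}^s$, put
$$U_\omega(z)=U(z)+\sum_i\omega_i\ell_i(z)\,g .$$
If $U$ is uniform, so is each $U_\omega$. By (8) and a union bound, there is a $U$ with $(U_\omega)_*\nu\in\mathcal D$ for all $\omega$. Now
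$$\sum_\omega(-1)^{|\omega|}[U_\omega z]=[Uz]\prod_{i=1}^s\big(1-[\ell_i(z)g]\big).$$
The product is zero for $z\notin A$. For $z\in A$, it equals $(1-[g])^s=2^{s-1}(1-[g])$. Hence
$$2^{s-1}(1-[g])\,U_*(\nu1_A)\in\Gamma. \tag{9}$$
We apply (9) twice.

*First application.* The support of $\nu$ has between $2$ and $2k$ points, and $\nu=\pm1$ on it. Repeatedly split the current set by a coordinate that is not constant on it, and keep the smaller part. This isolates one point using $1\le s_1\le\log_2(2k)<L/4$ affine forms. For the resulting $A$, the element $U_*(\nu1_A)$ is a unit of $\mathbb Z[G]$. So
$$2^{s_1-1}(1-[g])\in\Gamma. \tag{10}$$

*Second application.* We multiply separating polynomials, an idea from [ASW]. Pick a point $y$ of $Y$ that is not in $X$. By genericity, there is a polynomial $P$ of degree at most $2r$ that equals $1$ at $y$ and $0$ on the rest of $Y$. Likewise, each $x\in X$ has a polynomial $P_x$ of degree at most $2r$ that equals $1$ at $x$ and $0$ on the rest of $X$. Choose affine forms $\ell_x$ with $\ell_x(x)=1$ and $\ell_x(y)=0$. The polynomial
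$$P\cdot\Big(1+\sum_{x\in X}\ell_xP_x\Big)$$
has degree at most $4r+1$, and on $X\cup Y$ it is the indicator of $y$.

Consequently, some monomial of degree $s_2\le4r+1$ has odd sum against $\nu$. We have $s_2\ge1$ because $\nu$ has total mass zero, and $s_2<L/4$ because $2^{8r}\le K$. Apply (9) with the variables of this monomial as the forms. We obtain
$$2^{s_2-1}(1-[g])\,\xi\in\Gamma \tag{11}$$
for some $\xi\in\mathbb Z[G]$ with odd coefficient sum.

Since $G$ has exponent $2$, we have $\xi^2\equiv1\pmod 2$. Repeated squaring gives $\xi^{2^{s_1}}\equiv1\pmod{2^{s_1}}$. Multiply (11) by $\xi^{2^{s_1}-1}$ and use (10). It follows that $2^{s_2-1}(1-[g])\in\Gamma$, and hence $q(1-[g])\in\Gamma$. Taking $g=a+b$ and multiplying by $[a]$ gives $\gamma\in\Gamma$.

**Step 3: popular shifts are approximate periods.** Let $(X,Y)$ be random again. On $K$-tuples, put $H=\mathbb E[h\mid\Sigma]$, and let $\operatorname{err}(\tau)$ be the conditional expectation of $(h-H)^2$ given type $\tau$. Thus
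$$\sum_\tau\pi(\tau)\operatorname{err}(\tau)=\|Qh\|^2 .$$
We claim that if $\Delta\in\mathcal D$ and $\tau,\tau+\Delta\in\mathcal T_{C+1}$, then
$$\big(h(\tau+\Delta)-h(\tau)\big)^2\le2^{L+1}\big(\operatorname{err}(\tau)+\operatorname{err}(\tau+\Delta)\big). \tag{12}$$

For each type $\zeta$ of size $K-k$, let $Z_\zeta$ be a tuple whose first $j$ coordinates are fixed and have type $\zeta$. Its other coordinates are uniform and independent of $(X,Y)$.

Condition on the first $j$ coordinates of $X$, and suppose $\sigma\le\tau$ entrywise. The tuple $(X,Z_{\tau-\sigma})$ then has type $\tau$, and all its other coordinates are uniform. Since $H$ is symmetric,
$$\mathbb E\Big[1_{\sigma\le\tau}\big(h(\tau)-H(X,Z_{\tau-\sigma})\big)^2\Big]\le\operatorname{err}(\tau).$$
The same inequality holds with $Y,\sigma',\tau+\Delta$ in place of $X,\sigma,\tau$.

The event $\mathcal B\cap\{\sigma'-\sigma=\Delta\}$ has probability at least $2^{-L}$. On this event, the vector $\zeta=\tau-\sigma=\tau+\Delta-\sigma'$ is nonnegative, because $(K-k)/d\gg\sqrt{nK}$. Moreover, $(X,Z_\zeta)$ and $(Y,Z_\zeta)$ have the same syndrome, so $H$ takes the same value on them. The inequality $(x-y)^2\le2(x-z)^2+2(y-z)^2$ now gives (12).

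**Step 4: chaining.** Write $\gamma$ as a sum of elements of $\mathcal D$. Apply Fact B, in the maximum norm, to these elements together with $-\gamma$. Rotate the order cyclically so that $-\gamma$ comes last, and delete loops. This gives distinct points $0=z_0,z_1,\dots,z_T=\gamma$ with
$$z_{i+1}-z_i\in\mathcal D,\qquad \|z_i\|_\infty\le4d\sqrt{LK}.$$
In particular, $T\le K^{O(1)}=2^{o(n)}$.

For $\tau\in\mathcal T_C$, every $\tau+z_i$ lies in $\mathcal T_{C+1}$. The ratio $\pi(\tau)/\pi(\tau+z_i)$ is a quotient of two products of $\|z_i\|_1/2$ integers, each equal to $(K/d)(1+O(\sqrt{n/K}))$. Therefore
$$\pi(\tau)\le e^{O(\sqrt{nL})}\pi(\tau+z_i)=2^{o(n)}\pi(\tau+z_i).$$
By Cauchy–Schwarz and (12),
$$\big(h(\tau+\gamma)-h(\tau)\big)^2\le T\,2^{L+2}\sum_{i=0}^T\operatorname{err}(\tau+z_i).$$
Multiplying by $\pi(\tau)$ and summing over $\mathcal T_C$ proves the lemma. ∎

*Proof of Proposition 5.* If the conclusion fails, then $p(n,k)=2^{-o(n)}$ along a subsequence. Lemmas 6, 7 and 8 give
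$$\frac1{4K}\le2^{o(n)}\|Qh\|^2\le2^{-\Omega(n)} .$$
This contradicts $K=2^{o(n)}$. ∎

This completes the proof of Theorem 1.

## 6. Proofs of the corollaries

Fix $r\ge3$, and let $\mathcal C_i$ be the family of correctable $i$-sets. By Theorem 1(a), $|\mathcal C_i|=(1-2^{-\Omega(n)})\binom Ni$ uniformly for $i\le(1-\varepsilon)k_*$.

*Proof of Corollary 2.* For the first bound we use a Rayleigh quotient on a Hamming ball, as in [NS]. Let $f$ be any Boolean function, and let $P$ be uniform in $\mathrm{RM}(r,n)$. Put $k=\lfloor(1-\varepsilon)k_*\rfloor$ and, for $i\le k$,
$$W(P)=\sum_x(-1)^{f(x)+P(x)},\qquad \Psi_i(P)=|\mathcal C_i|^{-1/2}\sum_{S\in\mathcal C_i}\ \prod_{x\in S}(-1)^{f(x)+P(x)} .$$
The average of $(-1)^{\sum_{x\in S}P(x)}$ is $1$ if $\Sigma(S)=0$, and $0$ otherwise. Distinct correctable sets have distinct syndromes, so the $\Psi_i$ are orthonormal.

For $i\le i'$, a triple $(S,x,S')$ contributes to $\mathbb E[\Psi_iW\Psi_{i'}]$ only if $\Sigma(S\triangle\{x\})=\Sigma(S')$. Parity excludes $i=i'$. If $i<i'$, the correctability of $S'$ forces $S'=S\cup\{x\}$. Since subsets of correctable sets are correctable, the only nonzero entries are
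$$\mathbb E[\Psi_iW\Psi_{i+1}]=(i+1)\sqrt{|\mathcal C_{i+1}|/|\mathcal C_i|}=(1+o(1))\sqrt{(i+1)N}.$$
Take $\Psi=\sum_{k-\sqrt k<i\le k}\Psi_i$. Then
$$\max_PW(P)\ge\frac{\mathbb E[\Psi^2W]}{\mathbb E\Psi^2}=(2-o(1))\sqrt{kN}.$$
The distance from $f$ to $P$ is $(N-W(P))/2$. Letting $\varepsilon\to0$ proves the first bound.

For the second bound, apply Theorem 1(b) with $k=\lceil(1+\varepsilon)k_*\rceil$ and with $k+1$. More than half of all syndromes are sums of at most $k+1$ columns $v(x)$. A subset of a finite abelian group with density above $1/2$ has the whole group as its sumset. So every syndrome is a sum of at most $2k+2$ columns. ∎

*Proof of Corollary 3.* The link between decoding and designs is due to [AAGW]; we give a direct argument. Expanding the tensor power gives
$$\mathbb E_P(\psi_P\psi_P^*)^{\otimes k}=N^{-k}\sum_su_su_s^*,\qquad u_s=\sum_{X:\,\Sigma(X)=s}|X\rangle .$$
The Haar moment is the projection onto the symmetric subspace, divided by its dimension $\binom{N+k-1}k$.

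If $S\in\mathcal C_k$, the only $k$-tuples with syndrome $\Sigma(S)$ are the $k!$ orderings of $S$. Let $\Pi$ be the projection onto the span of the corresponding vectors $u_{\Sigma(S)}$. Since $k!/N^k\ge\binom{N+k-1}k^{-1}$, both moments dominate $\binom{N+k-1}k^{-1}\Pi$. For $k\le(1-\varepsilon)k_*$, this operator has trace $1-2^{-\Omega(n)}$, which proves the first claim.

For $k\ge(1+\varepsilon)k_*$, the phase-state moment has rank at most $2^{D_n}=o\big(\binom{N+k-1}k\big)$. So the trace distance tends to $1$.

Finally, a Haar-random state has squared overlap at least $\delta$ with a given state with probability $(1-\delta)^{N-1}$. With high probability, it therefore has overlap $o(1)$ with all of the at most $2^{D_n}$ phase states. A tester must distinguish the two ensembles, so it needs $(1-o(1))k_*$ copies. ∎

## References

- **[AAGW]** O. Alrabiah, S. Arunachalam, S. Grewal, J. Wright, *No low-degree tests for quantum states*, arXiv:2608.00265.
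- **[ABDY]** S. Arunachalam, S. Bravyi, A. Dutt, T. Yoder, *Optimal algorithms for learning quantum phase states*, TQC 2023.
- **[AS]** E. Abbe, C. Sandon, *A proof that Reed–Muller codes achieve Shannon capacity on symmetric channels*, FOCS 2023.
- **[ASW]** E. Abbe, A. Shpilka, A. Wigderson, *Reed–Muller codes for random erasures and errors*, IEEE Trans. Inf. Theory 61 (2015); arXiv:1411.4590.
- **[CL]** G. Cohen, S. Litsyn, *On the covering radius of Reed–Muller codes*, Discrete Math. 106/107 (1992).
- **[CM]** C. Carlet, S. Mesnager, *Improving the upper bounds on the covering radii of binary Reed–Muller codes*, IEEE Trans. Inf. Theory 53 (2007).
- **[D]** P. Delsarte, *Association schemes and t-designs in regular semilattices*, J. Combin. Theory Ser. A 20 (1976).
- **[EWS]** D. Elimelech, H. Wei, M. Schwartz, *On the generalized covering radii of Reed–Muller codes*, arXiv:2107.09902.
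- **[GS]** V. Grinberg, S. Sevast'yanov, *Value of the Steinitz constant*, Funct. Anal. Appl. 14 (1980).
- **[K+]** S. Kudekar, S. Kumar, M. Mondelli, H. Pfister, E. Şaşoğlu, R. Urbanke, *Reed–Muller codes achieve capacity on erasure channels*, IEEE Trans. Inf. Theory 63 (2017).
- **[KaS]** T. Kaufman, M. Sudan, *Algebraic property testing: the role of invariance*, STOC 2008.
- **[KeS]** P. Keevash, B. Sudakov, *Set systems with restricted cross-intersections and the minimum rank of inclusion matrices*, SIAM J. Discrete Math. 18 (2005).
- **[KZG]** R. Kueng, H. Zhu, D. Gross, *Low rank matrix recovery from Clifford orbits*, arXiv preprint, 2016.
- **[NS]** M. Navon, A. Samorodnitsky, *Linear programming bounds for codes via a covering argument*, Discrete Comput. Geom. 41 (2009).
- **[O]** R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
- **[RP]** G. Reeves, H. Pfister, *Reed–Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity*, IEEE Trans. Inf. Theory 70 (2024).
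- **[SS]** O. Sberlo, A. Shpilka, *On the performance of Reed–Muller codes with respect to random errors and erasures*, arXiv:1811.12447.
- **[SSV]** R. Saptharishi, A. Shpilka, B. L. Volk, *Efficiently decoding Reed–Muller codes from random errors*, arXiv:1503.09092.
- **[W]** V. K. Wei, *Generalized Hamming weights for linear codes*, IEEE Trans. Inf. Theory 37 (1991).
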